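\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\w}{\omega}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IT}{\mathbb T}
\newcommand{\IR}{\mathbb R}
\newcommand{\IF}{\mathbb F}
\newcommand{\U}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Potential density and topologizability]{Potentially dense sets in abelian groups
and a non-topologizable solvable group}
\author{Claude}
\date{Autonomous unpublished manuscript}
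\keywords{Potentially dense set, Zariski topology, precompact group, non-topologizable group}
\subjclass{22A05, 54H11, 20K45, 20F16}

\begin{document}

\begin{abstract}
In 1946 Markov asked which subsets of a group are dense in some Hausdorff group topology. We
solve this problem for all abelian groups. The criterion is algebraic, and when it holds the
topology can be chosen precompact. More generally, we determine exactly when the Zariski closure
of a subset of an abelian group is its closure in some Hausdorff group topology. We also construct,
in ZFC, a solvable group of cardinality $\aleph_1$ and derived length $3$ whose only Hausdorff group
topology is discrete. Both parameters are the least possible for an infinite group.
\end{abstract}

\maketitle

\section{Principal Problems}

A subset of a group $G$ is {\em potentially dense} if it is dense in some Hausdorff group topology
on $G$. Our subject is the following problem of Markov \cite{Mar}.

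\begin{problem}\label{pr1}
Describe the potentially dense subsets of a group $G$ in algebraic terms.
\end{problem}

The set $G\setminus\{1\}$ is potentially dense exactly when $G$ is {\em topologizable}, that is,
carries a non-discrete Hausdorff group topology. So Problem~\ref{pr1} contains another problem of
Markov.

\begin{problem}\label{pr2}
Which infinite groups are topologizable?
\end{problem}

For countable groups both problems are governed by the Zariski topology. Markov \cite{Mar} proved
that the Zariski closure of any subset of a countable group is its closure in some metrizable group
topology. Banakh, Protasov and Sipacheva \cite{BPS} obtained a Zariski criterion for the
topologizability of a set acted on by a countable monoid. They also covered monoids whose
cardinality does not exceed the pseudocharacter of the Zariski topology. Such hypotheses provide
enough points to meet the continuity requirements one at a time. We study what happens without them.

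The earlier work on Problem~\ref{pr1} for uncountable abelian groups is surveyed in
\cite[\S1.3]{BDT}. Extending a theorem of Tkachenko and Yaschenko \cite{TY}, Dikranjan and
Shakhmatov \cite{DS3} proved that in an abelian group of cardinality at most $2^{\mathfrak c}$ the
Zariski closure of any set is its closure in a precompact group topology. In \cite{DS1} they observed
that a potentially dense subset $X$ of an abelian group $G$ satisfies
\begin{equation}\label{eq:DS}
|nG|\le 2^{2^{|nX|}}\quad\text{for all }n\ge1,
\end{equation}
and they treated uncountable sets $X$ in groups with $|nG|=|G|$ for all $n\ge1$. The general case
was left open.

We solve Problem~\ref{pr1} for all abelian groups (Theorem~\ref{main}). Let $|Y/S|$ denote the
number of cosets of a subgroup $S$ that meet a set $Y$. Call a set $Y\subset G$ {\em thin} if there
are integers $n,r,k\ge1$ such that $nG$ is infinite and
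\begin{equation}\label{eq:thin}
|nG|>2^{2^\kappa},\quad\text{where }\kappa=|nY/nrG|+|nr^kY|.
\end{equation}
We prove that {\em a subset of an unbounded abelian group is potentially dense if and only if it is
not a finite union of thin sets}. In an infinite bounded group the same condition must hold in each
of the finitely many Zariski components. The criterion is strictly stronger than Zariski density
combined with \eqref{eq:DS} (Example~\ref{ex:new}). It is a special case of Theorem~\ref{main0},
which solves for all abelian groups the realization problem for the Zariski closure, stated in
\cite[\S4]{DS3}.

Our second result concerns Problem~\ref{pr2}. Infinite non-topologizable groups were found by Shelah
\cite{Sh80} under CH, and by Hesse \cite{Hesse} and Ol'shanskii \cite{Ol80} in ZFC; see
\cite{KT,KOO,PR} for later examples. These groups come from small cancellation theory and
Burnside-type constructions. We show that {\em an infinite solvable group can be non-topologizable}
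(Theorem~\ref{solv}). Our example is a central extension of a wreath product of abelian groups by a
group of prime order. We also note a short answer to a question of \cite{BPS} on topologies with
continuous squaring (Example~\ref{ex:square}).

Section~\ref{s:zar} deals with the Zariski topology and with the necessary conditions for density.
Section~\ref{s:hom} constructs homomorphisms into tori under which given sets have dense images.
Section~\ref{s:form} constructs the bilinear form behind the solvable example. The main theorems are
proved in Section~\ref{s:main}.

\section{The Zariski topology and ample sets}\label{s:zar}

The {\em Zariski topology} on a group $G$ has as a closed subbase the solution sets of equations
$g_0x^{\pm1}g_1\cdots x^{\pm1}g_n=1$ with $g_i\in G$. It is contained in every Hausdorff group
topology on $G$.

For an abelian group $G$ and $n\in\IZ$, put $G[n]=\{x\in G:nx=0\}$; thus $G[0]=G$. The group is
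{\em bounded} if $G[n]=G$ for some $n\ge1$. We use the following known facts.
\begin{itemize}
\item The Zariski closed subsets of an abelian group $G$ are the finite unions of cosets of the
subgroups $G[n]$, and the Zariski topology is Noetherian \cite{Br,DS2}.
\item If a group is covered by finitely many cosets of subgroups, then one of these subgroups has
finite index (Neumann's lemma \cite{Ne}).
\item A Hausdorff space with a dense subset of cardinality at most $\kappa$ has at most
$2^{2^\kappa}$ points \cite[1.5.3]{En}.
\item For infinite $\kappa$, a product of $2^\kappa$ separable spaces has a dense subset of
cardinality at most $\kappa$ \cite[2.3.15]{En}.
\end{itemize}

By the first fact, a Zariski closed set has finitely many irreducible components, and each is a
coset $C$ of some subgroup $H=G[m]$. Irreducibility forces every subgroup $H[n]\ne H$ to have
infinite index in $H$. Hence $nH$ is either zero or infinite. Moreover, every proper Zariski closed
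subset of $C$ is a finite union of cosets of subgroups $H[n]$ of infinite index in $H$.

\begin{definition}\label{d:ample}
Let $C_l=c_l+H_l$, $1\le l\le s$, be the irreducible components of a non-empty Zariski closed subset
of an abelian group. A {\em chain} is a finite sequence of pairs $(l_1,n_1),\dots,(l_k,n_k)$ with
$1\le l_i\le s$ and $n_i\ge1$. It determines the subgroups
$$
S_0=0,\qquad S_i=S_{i-1}+n_iH_{l_i}.
$$
A tuple $(Y_1,\dots,Y_s)$ of non-empty sets $Y_l\subset C_l$ is {\em thick} if
\begin{enumerate}
\item[(a)] $nY_l$ is infinite whenever $nH_l\ne0$;
\item[(b)] every chain satisfies $|S_k|\le2^{2^\kappa}$, where
$\kappa=\aleph_0+\sum_{i=1}^k|n_iY_{l_i}/S_{i-1}|$.
\end{enumerate}
A set $X$ with Zariski closure $C_1\cup\dots\cup C_s$ is {\em ample} if, whenever each $X\cap C_l$
is partitioned into finitely many parts, there are parts $Y_l\subset X\cap C_l$ that form a thick
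tuple.
\end{definition}

\begin{proposition}\label{p:nec}
Let $X$ be a non-empty subset of an abelian group $G$. If the Zariski closure of $X$ equals its
closure in some Hausdorff group topology, then $X$ is ample.
\end{proposition}

\begin{proof}
Bars denote closures in the given topology. Fix $l$ and a finite partition of $X\cap C_l$ into
non-empty parts. The coset $C_l$ is covered by the closures of the parts and by the sets
$C_l\cap C_{l'}$ with $l'\ne l$. Each of the latter sets is covered by finitely many cosets of
subgroups of infinite index in $H_l$. The same holds for the closure of any part that violates (a).
The closure of any other part $Y$ lies in a coset of $\overline{\la Y-Y\ra}\subset H_l$. By Neumann's
lemma, there is a part $Y_l$ that satisfies (a) and for which
$H_l=F_l+\overline{\la Y_l-Y_l\ra}$ with $F_l$ finite.

Take a chain, and let $\kappa$ be as in (b). We show by induction that $S_i\subset\overline{E_i}$ for
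a subgroup $E_i$ of cardinality at most $\kappa$. Put $E_0=0$. Given $E_{i-1}$, choose a set $Z$ with
$|Z|\le\kappa$ and $n_iY_{l_i}\subset Z+S_{i-1}$, and put $E_i=\la E_{i-1}\cup Z\cup n_iF_{l_i}\ra$.
The closed subgroup $\overline{E_i}$ contains $n_iY_{l_i}$ and $n_iF_{l_i}$, so it contains
$n_iH_{l_i}$. Thus $|S_k|\le|\overline{E_k}|\le2^{2^\kappa}$.
\end{proof}

Now consider the components of $G$ itself. By Neumann's lemma one of them is a coset of a subgroup
$H=G[m]$ of finite index. The cosets of $H$ are irreducible, closed and cover $G$, so they are all the
components. We call them the {\em Zariski components} of $G$. If $G$ is unbounded, then $H=G$. If $G$
is bounded, then one can take for $m$ the least positive integer such that $mG$ is finite.

\begin{proposition}\label{p:thin}
Let $C_1,\dots,C_s$ be the Zariski components of an infinite abelian group $G$. A tuple of sets
$Y_l\subset C_l$ is thick if and only if none of these sets is thin.
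\end{proposition}

\begin{proof}
Suppose that the tuple is thick and that $Y=Y_l$ is thin, with $n,r,k,\kappa$ as in
\eqref{eq:thin}. Then $|nr^iY/nr^{i+1}G|\le\kappa$ for all $i\ge0$.

If $\kappa$ is finite, then $nr^kH=0$ by (a), whereas $nH\ne0$. Take the largest $i$ with
$nr^iH\ne0$. Then $nr^{i+1}G$ is finite, so $nr^iY$ is finite, contrary to (a). If $\kappa$ is
infinite, apply (b) to the chain $(l,nr^k),(l,nr^{k-1}),\dots,(l,n)$. Since $H$ has finite index, we
get $|nG|=|nH|\le2^{2^\kappa}$, again a contradiction.

Conversely, suppose that no $Y_l$ is thin. Taking $r=1$ in \eqref{eq:thin}, we see that the sets
$Y_l$ are non-empty and satisfy (a). Assume that (b) fails for some chain, with the corresponding
cardinal $\kappa$. Take the least $i$ with $|S_i|>2^{2^\kappa}$, and put $Y=Y_{l_i}$. If $i=1$, then
$Y$ is thin with $n=n_1$ and $r=1$. So $i>1$.

Put $N=\gcd(n_1,\dots,n_{i-1})$, $g=\gcd(N,n_i)$ and $r=N/g$. Then $S_{i-1}=NH$ and $S_i=gH$. Since
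$NY$ lies in one coset of $NH$, we have $|gY/NH|\le|n_iY/NH|\le\kappa$. There is $M\ge1$ with
$|MY|\le\kappa$. Indeed, this is clear if $G$ is bounded, and otherwise $s=1$ and $M=n_1$ works. Let
$c$ be the largest divisor of $M$ coprime to $r$, and put $n=gc$. Then $nr=cN$, so
$|nY/nrG|\le\kappa$. For large $k$ the number $M$ divides $nr^k$, so $|nr^kY|\le\kappa$. Finally,
$gH=nH+NH$, so $|nG|>2^{2^\kappa}$. Thus $Y$ is thin, a contradiction.
\end{proof}

\begin{example}\label{ex:new}
Let $G=\IZ_4^{(\mathfrak c)}\oplus\IZ_2^{(\lambda)}$, where $\lambda=2^{2^{\mathfrak c}}$, and let
$X=\IZ_4^{(\w)}+2G$. Then $|X|=|2G|=\mathfrak c$ and $|2X|=\aleph_0$. Hence the subgroup $X$ is
Zariski dense and satisfies \eqref{eq:DS}. However, $X/2G$ is countable and $4X=0$, so $X$ is thin.
By Propositions~\ref{p:nec} and~\ref{p:thin}, it is not potentially dense.
\end{example}

We turn to non-abelian groups. The following proposition is essentially known. We prove it because
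it shows that Theorem~\ref{solv} is sharp.

\begin{proposition}\label{p:solv}
\begin{enumerate}
\item A group with an infinite solvable normal subgroup has non-discrete Zariski topology. If such a
group is countable, it is topologizable.
\item Every infinite metabelian group is topologizable.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Let $N$ be the last infinite term of the derived series of the given normal subgroup. Since $N'$
is finite, the centralizer in $N$ of any finite subset of $N$ has finite index.

Suppose that $1$ is isolated in the Zariski topology. Then every $x\ne1$ satisfies one of finitely
many equations $u_j(x)=c_j$. Here $c_j\ne1$, and $u_j(x)$ is a product of conjugates of $x^{\pm1}$ by
elements of a finite set $T$. Choose $z_1,z_2,\ldots\in N$ inductively so that, for all $i<i'$, the
$T$-conjugates of $z_i$ commute with those of $z_{i'}$, and $z_{i+1}\cdots z_{i'}\ne1$. Colour the pair
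$i<i'$ by an equation that $z_{i+1}\cdots z_{i'}$ satisfies. Ramsey's theorem gives a monochromatic
triangle, and then $c_j^2=c_j$, a contradiction. The second assertion follows from Markov's theorem.

2. If $G'$ is infinite, put $A=G'$. Otherwise all centralizers have finite index, so $G$ has an
infinite abelian subgroup $A$. Give $A$ its finest precompact group topology, which is Hausdorff and
non-discrete. Every inner automorphism of $G$ either restricts to a topological automorphism of $A$
or fixes an open subgroup of $A$ pointwise. So declaring $A$ open defines a group topology on $G$.
\end{proof}

It is asked in \cite[\S2]{BPS} whether some infinite group has no non-discrete shift-invariant
Hausdorff topology in which $x\mapsto x^2$ is continuous. Ol'shanskii's group \cite{Ol80}, taken with
a suitable exponent, is such a group.

\begin{example}\label{ex:square}
For odd $n\ge665$, Adian \cite[Ch.~VII]{Ad} constructed a torsion-free group $A$ with infinite cyclic
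centre $\la z\ra$ such that $A/\la z\ra$ is infinite of exponent $n$. Take $n=1023$, put
$G=A/\la z^n\ra$, and let $C$ be the finite image of $\la z\ra$ in $G$. In $A$, the equality
$x^n=z^{nk}$ implies $x=z^k$. Hence $x^n\in C\setminus\{1\}$ for all $x\in G\setminus C$, and
$$
\{1\}=\bigcap_{c\in C\setminus\{1\}}\{x\in G:x\ne c\text{ and }x^{1024}\ne cx\}.
$$
Since $1024=2^{10}$, this set is open in every Hausdorff topology with continuous shifts and
squaring. In the notation of \cite{BPS}, the topology $\zeta_{G_2}$ is discrete.
\end{example}

\section{Homomorphisms with prescribed dense images}\label{s:hom}

As in \cite{DS1,DS3}, our topologies come from homomorphisms into powers of $\IT=\IR/\IZ$. In those
papers one cardinal controls the construction. Here the multiples of a set may have different
cardinalities in different quotients, and we treat these cardinals in increasing order.

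For $t\in\IT$, let $\|t\|$ be the distance from $t$ to $0$. Fix an infinite cardinal $\kappa$, and
put $L=\IT^{2^\kappa}$ and $K=L^\w$. The group $L$ is divisible, and its torsion-free rank and all its
$p$-ranks equal $|L|=2^{2^\kappa}$. So it contains a copy of every abelian group of cardinality at most
$|L|$.

We call the factors of $K=L^\w$ {\em blocks}. For $d\in K$ and $m\ge1$, let $W(d,m)$ be the set of
$u\in K$ such that every coordinate $t$ of $u-d$ in the blocks $0,\dots,m-1$ satisfies $\|t\|\le1/m$.
Every neighbourhood of $d$ contains $W(d,m)$ for all large $m$, and
\begin{equation}\label{eq:W}
W(bd,m)\subset b\,W(d,m)\quad\text{for all integers }b\ge1.
\end{equation}
A homomorphism into $K$ is {\em strict} if it is injective even after block $0$ is deleted.

\begin{lemma}\label{l:step}
Let $B$ be a subgroup of an abelian group $A$, let $\varphi:B\to K$ be a homomorphism, and let
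$m\ge1$. Suppose that $y\in A$ and $w\in K$ satisfy $\varphi(ky)=kw$ whenever $ky\in B$. Then $\varphi$
extends to $B+\la y\ra$ so that $\varphi(y)-w$ vanishes outside block $m$. If $\varphi$ is strict and
$|B|<|L|$, then the extension can be chosen strict.
\end{lemma}

\begin{proof}
For the first assertion put $\varphi(y)=w$. For the second, let $e\le\infty$ be the order of $y$
modulo $B$; we may assume that $e>1$. Let $P\subset L$ be the projection of $\varphi(B)+\la w\ra$ to
block $m$. Then $|P|<|L|$, while $L$ contains a direct sum of $|L|$ cyclic groups of order $e$. So
there is $v\in L$ of order $e$ with $\la v\ra\cap P=0$. Place $v$ in block $m$ and put
$\varphi(y)=w+v$. This defines an extension, and its $m$th block is non-zero at every element outside
$B$.
\end{proof}

\begin{lemma}\label{l:end}
If $B$ is a subgroup of an abelian group $B'$ with $|B'|\le|L|$, then every strict homomorphism
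$\varphi:B\to K$ extends to a monomorphism $B'\to K$.
\end{lemma}

\begin{proof}
Write $\varphi=(\varphi^0,\varphi^+)$, where $\varphi^0$ is block $0$. Since $\varphi^+$ is injective
and $L$ is divisible, $\varphi^0=f\circ\varphi^+$ for a homomorphism $f:L^{\w\setminus\{0\}}\to L$.
Extend $\varphi^+$ to $B'$, and choose a homomorphism $\psi:B'\to L$ with kernel $B$. Then
$(f\circ\varphi^++\psi,\varphi^+)$ is the required extension.
\end{proof}

The next lemma is a uniform variant of the Kronecker--Weyl theorem of \cite{DS3}. Its proof is the
classical argument for lacunary sets.

\begin{lemma}\label{l:count}
Let $B$ be a countable abelian group. For each $k\in\w$, let $e_k\ge0$ and $m_k\ge1$ be integers,
let $w_k\in K[e_k]$, and let $E_k\subset B[e_k]$ be a non-empty set that cannot be covered by finitely
many cosets of subgroups $B[n]$ with $n\notin e_k\IZ$. Then there are points $y_k\in E_k$ and a strict
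homomorphism $\varphi:B\to K$ such that $\varphi(y_k)\in W(w_k,m_k)$ for all $k$.
\end{lemma}

\begin{proof}
Call a character $\chi:B\to\IT$ {\em $(F,\e)$-small} if $\|\chi(x)\|\le\e$ for all $x\in F$. We first
show that, for every $k$, every finite $F\subset B$ and every $\e>0$, there is $y\in E_k$ with the
following property: each point of $\IT[e_k]$ is within $1/(2m_k)$ of $\chi(y)$ for some $(F,\e)$-small
$\chi$.

If $e_k>0$, then $\la F\ra[e_k]$ is finite, so some $y\in E_k$ has order exactly $e_k$ modulo
$\la F\ra$. The characters that vanish on $F$ then suffice. They also suffice if $e_k=0$ and some
$y\in E_k$ has order greater than $m_k$ modulo $\la F\ra$. In the remaining case $m_k!E_k$ is an infinite
subset of $\la F\ra$, so some homomorphism $h:B\to\IR$ is unbounded on $E_k$. Scale it so that
$|h|\le\e$ on $F$, choose $y\in E_k$ with $|h(y)|\ge1$, and use the characters $th \bmod 1$ for
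$0\le t\le1$.

Enumerate $B=\{b_k:k\in\w\}$. Choose $y_k\in E_k$ successively with the above property for
$$
F_k=\{b_0,\dots,b_k,y_0,\dots,y_{k-1}\},\qquad \e_k=2^{-k-3}/\max_{i\le k}m_i.
$$
Suppose that we are given $k_0\in\w$, a character $\chi$, and points $t_k\in\IT[e_k]$. For $k\ge k_0$
choose $(F_k,\e_k)$-small characters $\chi_k$ successively so that
$$
\|(\chi+\chi_{k_0}+\dots+\chi_k)(y_k)-t_k\|\le1/(2m_k).
$$
The series $\chi'=\chi+\sum_{k\ge k_0}\chi_k$ converges pointwise. It satisfies
$\|\chi'(y_k)-t_k\|\le1/m_k$ for $k\ge k_0$, and $\|(\chi'-\chi)(b_{k_0})\|\le1/4$. If $b_{k_0}\ne0$, we
can start with $\|\chi(b_{k_0})\|\ge1/3$ and obtain $\chi'(b_{k_0})\ne0$.

Each coordinate of $\varphi$ will be such a character $\chi'$, with $t_k$ the corresponding coordinate
of $w_k$. To each $k_0$ with $b_{k_0}\ne0$ assign its own coordinate in a block numbered at least
$\max_{i\le k_0}m_i$, and arrange there that $\chi'(b_{k_0})\ne0$. The sets $W(w_k,m_k)$ with $k<k_0$
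impose no condition on this coordinate. In all other coordinates use $k_0=0$ and $\chi=0$.
\end{proof}

\begin{theorem}\label{t:hom}
Let $G$ be an abelian group, let $\U_1,\dots,\U_s$ be ultrafilters on $G$, and let $X_l\in\U_l$. Let
$(\kappa_j)_{j\in J}$ be a finite non-empty family of distinct infinite cardinals. For $j\in J$, let
$\rho_j:G\to A_j$ be a homomorphism of abelian groups, and let $A'_j$ be a subgroup of $A_j$ with
$|A'_j|\le2^{2^{\kappa_j}}$. Suppose that there are integers $q_{lj}\ge0$ such that
$$
q_{lj}\rho_j(X_l)=0\qquad\text{and}\qquad
|n\rho_j(Y)|\ge\kappa_j\ \text{ for all }Y\in\U_l,\ n\notin q_{lj}\IZ.
$$
Then there are homomorphisms $\varphi_j:A_j\to K_j=\IT^{2^{\kappa_j}}$, injective on $A'_j$, such that
the map $(\varphi_j\circ\rho_j)_{j\in J}$ sends each $X_l$ onto a dense subset of
$\prod_{j\in J}K_j[q_{lj}]$.
\end{theorem}

\begin{proof}
Identify $K_j$ with $L_j^\w$, where $L_j=\IT^{2^{\kappa_j}}$. Fix dense sets
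$D_{lj}\subset K_j[q_{lj}]$ of cardinality at most $\kappa_j$. For $n\in\IZ$ put
$$
\nu_{lj}(n)=\min\{|n\rho_j(Y)|:Y\in\U_l\}.
$$
For infinite $\tau$, the set $\{n:\nu_{lj}(n)\le\tau\}$ is a subgroup of $\IZ$, and it increases with
$\tau$. Therefore $\nu_{lj}$ takes only finitely many values. Let $\tau_1<\dots<\tau_r$ list the
infinite values of all the functions $\nu_{lj}$, together with all the cardinals $\kappa_j$ and $|L_j|$.
Put $\tau_0=0$ and $J_i=\{j:\kappa_j\le\tau_i\}$.

Put $a^0_{lj}=q_{lj}$. For $i\ge1$, let $a^i_{lj}\ge0$ generate $\{n:\nu_{lj}(n)\le\tau_i\}$. Then
$a^i_{lj}$ divides $a^{i-1}_{lj}$, we have $a^r_{lj}=1$, and $a^i_{lj}=q_{lj}$ for $j\notin J_i$.
Replacing $X_l$ by a smaller member of $\U_l$, we may assume that
\begin{equation}\label{eq:few}
|a^i_{lj}\rho_j(X_l)|\le\tau_i\quad\text{for all }j\text{ and all }i\ge1.
\end{equation}

For $0\le i\le r$, let $\I^i_l$ be the ideal of subsets of $X_l$ generated by the sets $Y$ such that
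$$
|n\rho_j(Y)|<\tau_h\quad\text{for some }h>i,\ j\in J\text{ and }n\notin a^{h-1}_{lj}\IZ.
$$
For such $n$ we have $\nu_{lj}(n)\ge\tau_h$, so no generator belongs to $\U_l$. Hence
$X_l\notin\I^0_l$. Also $\I^0_l\supset\dots\supset\I^r_l=\{\emptyset\}$.

\begin{claim}\label{cl:ideal}
For $1\le i\le r$, the ideal $\I^i_l$ is the union of a family $\mathfrak J^i_l$ of at most $\tau_i$
ideals, each closed under unions of $\tau_i$ sets.
\end{claim}

\begin{proof}
For $h>i$, put $M_h=\{\tau_h\}$ if $\cf(\tau_h)>\tau_i$. Otherwise let $M_h$ be a set of at most
$\tau_i$ regular cardinals that lie strictly between $\tau_i$ and $\tau_h$ and are cofinal in $\tau_h$.
Let $T$ be a finite set of quadruples $t=(h,j,n,\mu)$ with $h>i$, $n\notin a^{h-1}_{lj}\IZ$ and
$\mu\in M_h$. The sets $\bigcup_{t\in T}Y_t$, where $Y_t\subset X_l$ and $|n\rho_j(Y_t)|<\mu$, form an
ideal. It is closed under unions of $\tau_i$ sets because $\cf(\mu)>\tau_i$. There are at most $\tau_i$
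choices of $T$, and the resulting ideals have union $\I^i_l$.
\end{proof}

An {\em address of level $i$} is a tuple $\sigma=(l,m,(d_j)_{j\in J_i})$ with $1\le l\le s$, $m\ge1$
and $d_j\in D_{lj}$. In stages $i=0,\dots,r$ we enlarge subgroups $B_j\subset A_j$, extend
homomorphisms $\varphi_j:B_j\to K_j$, and choose a set $Y_\sigma\subset X_l$ for each address $\sigma$
of level $i$. The following will hold at the end of stage $i$.
\begin{enumerate}
\item $B_j=0$ for $j\notin J_i$, and $|B_j|\le\tau_i$ for $j\in J_i$.
\item If $\tau_i<|L_j|$, then $\varphi_j$ is strict. Otherwise $A'_j\subset B_j$ and $\varphi_j$ is
injective on $A'_j$.
\item $Y_\sigma\notin\I^i_l$.
\item For $x\in Y_\sigma$ and $j\in J_i$, the element $a^i_{lj}\rho_j(x)$ lies in $B_j$, and its image
under $\varphi_j$ lies in $a^i_{lj}W(d_j,m)$.
\end{enumerate}
At stage $0$ take $B_j=0$ and $Y_\sigma=X_l$.

Now let $i\ge1$. An address $\sigma=(l,m,(d_j))$ of level $i$ restricts to an address $\sigma^-$ of
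level $i-1$. When working with $\sigma$, we write $a_j=a^{i-1}_{lj}$ and $b_j=a^i_{lj}$. We have
\begin{equation}\label{eq:old}
\varphi_j(a_j\rho_j(x))\in a_jW(d_j,m)\quad\text{for all }x\in Y_{\sigma^-}\text{ and }j\in J_i.
\end{equation}
For $j\in J_{i-1}$ this is condition (4). For the other $j$, the number $a_j=q_{lj}$ annihilates both
$\rho_j(x)$ and $d_j$.

By \eqref{eq:few}, the map $x\mapsto(b_j\rho_j(x))_{j\in J_i}$ splits $Y_{\sigma^-}$ into at most
$\tau_i$ fibres. A {\em task} is a pair $(\sigma,\J)$ with $\J\in\mathfrak J^i_l$. There are at most
$\tau_i$ tasks. Given a task, let $Z$ be the union of those fibres that do not belong to $\J$. By
Claim~\ref{cl:ideal}, $Y_{\sigma^-}\setminus Z\in\J\subset\I^{i-1}_l$. Therefore
\begin{equation}\label{eq:Z}
Z\notin\I^{i-1}_l.
\end{equation}

To {\em perform} the task means to choose $x\in Z$ and to extend the maps $\varphi_j$ so that the
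conclusion of (4) holds at $x$. It then holds on the whole fibre of $x$. Once all tasks are performed,
we let $Y_\sigma$ be the union of the fibres chosen for the tasks $(\sigma,\J)$. This set belongs to no
$\J\in\mathfrak J^i_l$, so (3) and (4) hold. It remains to perform the tasks while securing (1) and (2).

\smallskip
{\em Case 1}: $\tau_i=\aleph_0$. Then $i=1$, and $J_1$ consists of a single index $j$. Let $B$ be the
countable group generated by the sets $a^1_{lj}\rho_j(X_l)$, $1\le l\le s$. Enumerate the tasks by
$\w$. For the $k$th task put
$$
E_k=b_j\rho_j(Z),\qquad w_k=b_jd_j,\qquad m_k=m,\qquad e_k=a_j/b_j,
$$
with $e_k=1$ if $b_j=0$. If $n\notin e_k\IZ$, then $nb_j\notin a_j\IZ$. So \eqref{eq:Z} shows that
Lemma~\ref{l:count} applies. Put $B_j=B$, and let $\varphi_j$ be the strict homomorphism given by that
lemma. For the $k$th task choose $x\in Z$ with $b_j\rho_j(x)=y_k$. The conclusion of (4) is trivial if
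$b_j=0$ and follows from \eqref{eq:W} otherwise.

\smallskip
{\em Case 2}: $\tau_i>\aleph_0$. Well-order the tasks in type at most $\tau_i$ and perform them in
turn, taking unions at limit steps. Each task adds at most one generator to each $B_j$, $j\in J_i$.
Hence $|B_j|<\tau_i$ whenever a task is reached. By \eqref{eq:Z}, we can then choose $x\in Z$ such that
$$
n\rho_j(x)\notin B_j\quad\text{for all }j\in J_i\text{ and all }n\notin a_j\IZ
\text{ with }0<n\le a_j+mb_j.
$$

Fix $j\in J_i$. Nothing is required if $b_j=0$, so let $b_j\ne0$. Put $y=b_j\rho_j(x)$, and let $e$ be
the order of $y$ modulo $B_j$. We find $u\in W(d_j,m)$ such that $\varphi_j(ky)=kb_ju$ whenever
$ky\in B_j$.
\begin{itemize}
\item If $a_j\ne0$, then $e=a_j/b_j$, and $u$ is provided by \eqref{eq:old}.
\item If $a_j=0$ and $e=\infty$, take $u=d_j$.
\item If $a_j=0$ and $e<\infty$, then $e>m$. So the equation $eb_ju=\varphi_j(ey)$ has a solution that
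is within $1/m$ of $d_j$ in every coordinate.
\end{itemize}
Apply Lemma~\ref{l:step} with $w=b_ju$. Since block $m$ is divisible, we get
$\varphi_j(y)=b_j(u+v)$ for some $v$ vanishing outside block $m$. As $u+v\in W(d_j,m)$, the task is
performed.

If $\tau_i\le|L_j|$, then $\varphi_j$ was strict at the start of the stage, and Lemma~\ref{l:step}
keeps it strict. If $\tau_i=|L_j|$, we finish the stage by extending $\varphi_j$ to a monomorphism on
$B_j+A'_j$, using Lemma~\ref{l:end}. If $\tau_i>|L_j|$, then (2) is inherited from the previous stage.
This completes stage $i$.

\smallskip
After stage $r$, extend each $\varphi_j$ to $A_j$. It is injective on $A'_j$ by (2). The image of
$X_l$ lies in $\prod_jK_j[q_{lj}]$. By (3) and (4), it meets $\prod_jW(d_j,m)$ for all $m\ge1$ and all
$d_j\in D_{lj}$. So it is dense in $\prod_jK_j[q_{lj}]$.
\end{proof}

\section{An invariant form without large isotropic sets}\label{s:form}

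Fix an odd prime $p$. Let $Q$ be the multiplicative free abelian group with basis
$\{x_\xi:\xi<\w_1\}$, and let $V=\IF_p[Q]$. The group algebra of a free abelian group is an integral
domain. It has an involution $v\mapsto\bar v$ that inverts the group elements. An $\IF_p$-valued
function $\lambda$ on a group is {\em odd} if $\lambda(q^{-1})=-\lambda(q)$ for all $q$. We extend such
functions linearly to the group algebra.

\begin{theorem}\label{t:form}
There is an odd function $\lambda:Q\to\IF_p$ such that for every uncountable set $U\subset V$ there
are $u,v\in U$ and $g\in\{1,x_0\}$ with $\lambda(gu\bar v)\ne0$.
\end{theorem}

Shelah and Stepr\=ans \cite{SS} used Todorcevic's partitions \cite{To} to build an uncountable
symplectic space with no uncountable isotropic subspace. The additional feature here is that the form
$\lambda(u\bar v)$ is invariant under $Q$. The factor $g$ cannot be omitted, since the elements with
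$v=\bar v$ always form an isotropic subspace.

Fix distinct sequences $r_\xi\in2^\w$ for $\xi<\w_1$. Let $\Delta(\xi,\eta)$ be the least $n$ with
$r_\xi(n)\ne r_\eta(n)$. For each $\eta<\w_1$, write $\eta+1$ as the increasing union of finite sets
$F_n(\eta)$, $n\in\w$, with $\eta\in F_0(\eta)$. For $\xi<\eta$ put
$$
[\xi\eta]=\min\{\delta\in F_{\Delta(\xi,\eta)}(\eta):\delta>\xi\}.
$$
We list the elements of a $k$-element set $a\subset\w_1$ as $a(0)<\dots<a(k-1)$. The next lemma is a
form of Todorcevic's argument.

\begin{lemma}\label{l:tod}
Let $\A$ be an uncountable family of pairwise disjoint $k$-element subsets of $\w_1$. There is a
closed unbounded set $C\subset\w_1$ with the following property. For all $\delta\in C$,
$\gamma<\delta$, $N\in\w$ and $b\in\A$ with $\min b>\delta$, there is $a\in\A$ contained in the interval
$(\gamma,\delta)$ such that
$$
\Delta(a(i),b(i))\ge N\quad\text{and}\quad[a(i)b(i)]=\delta\qquad\text{for all }i<k.
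$$
\end{lemma}

\begin{proof}
For a $k$-tuple $s$ of finite binary strings, let $\A_s$ consist of those $a\in\A$ for which
$r_{a(i)}$ extends $s_i$ for all $i$. There are countably many tuples $s$. So there is a closed
unbounded set $C$ of limit ordinals such that, for $\delta\in C$, the members of every countable $\A_s$
lie below $\delta$, and every uncountable $\A_s$ has a member in each interval $(\gamma,\delta)$ with
$\gamma<\delta$.

Given $\delta,\gamma,N$ and $b$, increase $N$ so that $\delta\in F_N(b(i))$ for all $i$. For
$s=(r_{b(i)}|N)_i$, the family $\A_s$ contains $b$ and is therefore uncountable. Choose $b'\ne b$ in
$\A_s$ above $\delta$, and choose $M$ greater than all $\Delta(b'(i),b(i))$. For $s'=(r_{b'(i)}|M)_i$,
the family $\A_{s'}$ is also uncountable. Take $a\in\A_{s'}$ in $(\gamma,\delta)$ and above all the sets
$F_M(b(i))\cap\delta$. Then $N\le\Delta(a(i),b(i))<M$, which gives $[a(i)b(i)]=\delta$.
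\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:form}]
Let $Q_n$ be the free abelian group on the binary strings of length $n$. Let $h_n:Q\to Q_n$ send
$x_\xi$ to $r_\xi|n$. A {\em colour} is a pair $(n,\theta)$, where $\theta:Q_n\times Q_n\to\IF_p$ is odd
and finitely supported. We call $n$ its {\em depth}. There are countably many colours, so we can colour
$\w_1$ in such a way that each colour is taken on a stationary set.

Put $\lambda(q)=0$ if $q\in Q$ involves fewer than two variables. Otherwise consider the pairs
$\xi<\eta$ of indices of variables in $q$ for which $\Delta(\xi,\eta)$ is largest. Call the
lexicographically first of them the {\em leading pair} of $q$; this device is taken from
\cite[\S1]{Sh97}. Let $(\xi,\eta)$ be the leading pair and $(n,\theta)$ the colour of $[\xi\eta]$. Write
$q=q^-q^+$, where $q^-$ involves the variables with index less than $[\xi\eta]$ and $q^+$ involves the
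others. Put
$$
\lambda(q)=\theta\big(h_n(q^-),h_n(q^+)\big).
$$
The function $\lambda$ is odd, since $q$ and $q^{-1}$ have the same leading pair.

Let $U\subset V$ be uncountable. Only countably many elements of $V$ involve a given finite set of
variables. So the $\Delta$-system lemma provides
\begin{itemize}
\item a finite set $R\subset\w_1$ containing $0$;
\item an uncountable family $\A$ of pairwise disjoint $k$-element sets above $R$, with $k\ge1$;
\item a finite set $M\subset\IZ^k$ containing a non-zero vector, and non-zero elements $f_\mu\in V$,
$\mu\in M$, that involve only variables indexed by $R$,
\end{itemize}
such that
$$
v_a=\sum_{\mu\in M}f_\mu x_a^\mu\in U\quad\text{for all }a\in\A,
\qquad\text{where }x_a^\mu=\prod_{i<k}x_{a(i)}^{\mu_i}.
$$
Shrinking $\A$, we find $n$ such that for each $a\in\A$ the strings $r_\xi|n$, $\xi\in R\cup a$, are
distinct. Shrinking again, we may assume that the following data do not depend on $a$, when $R\cup a$ is
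listed in increasing order:
\begin{enumerate}
\item[(i)] the strings $r_\xi|n$ for $\xi\in R\cup a$;
\item[(ii)] for $\xi<\eta$ in $R\cup a$, the colour of $[\xi\eta]$ and the number of elements of
$R\cup a$ below $[\xi\eta]$.
\end{enumerate}

For $a,b\in\A$ and $g\in\{1,x_0\}$ we have
\begin{equation}\label{eq:prod}
gv_a\bar v_b=\sum_{\mu,\nu\in M}gf_\mu\bar f_\nu\,x_a^\mu x_b^{-\nu}.
\end{equation}
Call $(\mu,\nu)$ {\em linked} if $\mu_i\nu_i\ne0$ for some $i$. There is at least one linked pair. Put
$$
P_g=\sum_{(\mu,\nu)\text{ linked}}h_n(gf_\mu\bar f_\nu x_a^\mu)\otimes h_n(x_b^{-\nu})
\in\IF_p[Q_n\times Q_n].
$$
By (i), this element does not depend on $a$ and $b$. The map $h_n$ is injective on the monomials in
the variables indexed by $R\cup a$. Hence the summands are non-zero and have disjoint supports, and
$P_1\ne0$.

We have $P_{x_0}=zP_1$, where $z=(h_n(x_0),1)$ has infinite order. If both $P_1$ and $zP_1$ were fixed
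by the involution, we would get $(z-z^{-1})P_1=0$, which is impossible. So we can fix $g\in\{1,x_0\}$
with $P_g\ne\bar P_g$. There is then a finitely supported odd function $\theta$ with
$\theta(P_g)\ne0$.

Let $C$ be given by Lemma~\ref{l:tod}. Choose a countable ordinal $\beta>\max R$ that is a limit of
points of $C$ of colour $(n,0)$ and also of points of $C$ of colour $(n,\theta)$. Choose $b\in\A$ above
$\beta$, and put $F=\bigcup_{\eta\in b}F_n(\eta)$. Choose $\gamma<\beta$ above $R\cup(F\cap\beta)$.
Choose $N\ge n$ exceeding the depths of the colours in (ii) and of the colours of all points of $F$.
Finally, choose $\delta_0,\delta_1\in C\cap(\gamma,\beta)$ of colours $(n,0)$ and $(n,\theta)$
respectively. For $\e=0,1$, Lemma~\ref{l:tod} gives $a_\e\in\A$ in $(\gamma,\delta_\e)$ such that
\begin{equation}\label{eq:a}
r_{a_\e(i)}|N=r_{b(i)}|N\quad\text{and}\quad[a_\e(i)b(i)]=\delta_\e\qquad\text{for all }i<k.
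\end{equation}

\begin{claim}
$\lambda(gv_{a_1}\bar v_b)-\lambda(gv_{a_0}\bar v_b)=\theta(P_g)$.
\end{claim}

\begin{proof}
We compare corresponding monomials $q_\e=q'x_{a_\e}^\mu x_b^{-\nu}$ of \eqref{eq:prod}, where $q'$
involves only variables indexed by $R$. The only pairs in $R\cup a_\e\cup b$ with $\Delta\ge n$ are the
pairs $(a_\e(i),b(i))$.

If $(\mu,\nu)$ is linked, then one of these is the leading pair of $q_\e$. By \eqref{eq:a}, the value
$\lambda(q_\e)$ is computed from the colour of $\delta_\e$, with $q_\e^-=q'x_{a_\e}^\mu$ and
$q_\e^+=x_b^{-\nu}$. So the linked pairs contribute $0$ for $\e=0$ and $\theta(P_g)$ for $\e=1$.

Suppose that $(\mu,\nu)$ is not linked. We show that $\lambda(q_0)=\lambda(q_1)$, and we may assume
that these monomials involve at least two variables. All values of $\Delta$ on their indices are less
than $n$. By (i), the leading pairs $(\xi_\e,\eta_\e)$ of $q_0$ and $q_1$ have the same value of $\Delta$
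and occupy the same positions in the sets $R\cup a_\e\cup b$.

We assert that the ordinals $[\xi_\e\eta_\e]$ have the same colour, of depth at most $N$, and cut the
sets $R\cup a_\e\cup b$ at the same place. If $\eta_\e\in R\cup a_\e$, this follows from (ii). Otherwise
$\eta_0=\eta_1\in b$, and $[\xi_\e\eta_\e]$ is the least element above $\xi_\e$ of a fixed subset of $F$.
Either $\xi_0=\xi_1$, or both lie in the interval $(\gamma,\beta)$. This interval misses $F$ and
contains $a_0\cup a_1$. So $[\xi_0\eta_0]=[\xi_1\eta_1]\in F$, and the assertion follows.

By \eqref{eq:a}, $r_{a_0(i)}|N=r_{a_1(i)}|N$ for all $i$. Hence $\lambda(q_0)=\lambda(q_1)$.
\end{proof}

Since $\theta(P_g)\ne0$, one of the two values $\lambda(gv_{a_\e}\bar v_b)$ is non-zero.
\end{proof}

\section{Potential density and topologizability}\label{s:main}

We can now prove the main results. The first solves the realization problem for the Zariski closure in
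abelian groups.

\begin{theorem}\label{main0}
For a non-empty subset $X$ of an abelian group $G$, the following are equivalent:
\begin{enumerate}
\item the Zariski closure of $X$ is its closure in some Hausdorff group topology;
\item the Zariski closure of $X$ is its closure in some precompact Hausdorff group topology;
\item $X$ is ample.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (1), and (1) implies (3) by Proposition~\ref{p:nec}. Assume (3), and use the
notation of Definition~\ref{d:ample}.

There are ultrafilters $\U_l\ni X\cap C_l$ such that every tuple of sets $Y_l\in\U_l$ with
$Y_l\subset X\cap C_l$ is thick. Otherwise the compact space $\prod_l\beta(X\cap C_l)$ would be covered
by finitely many clopen boxes defined by tuples that are not thick. The sets occurring in these tuples
generate finite partitions of the sets $X\cap C_l$. Every tuple of non-empty parts lies coordinatewise
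in one of these tuples. Since thickness passes to larger sets, this contradicts (3).

Conditions (a) and (b) are unaffected by translating the sets $Y_l$. We therefore translate $\U_l$ by
$-c_l$, so that it contains $X_l=(X-c_l)\cap H_l$.

Let $\kappa$ be an infinite cardinal. Call a chain a {\em $\kappa$-chain} if there are sets
$Y_l\in\U_l$ with $|n_iY_{l_i}/S_{i-1}|<\kappa$ for all $i$. Let $S(\kappa)$ be the sum of the subgroups
$nH_l$ over all pairs $(l,n)$ that occur in $\kappa$-chains. Since $\IZ$ is Noetherian, finitely many
pairs suffice. A concatenation of $\kappa$-chains is a $\kappa$-chain, so $S(\kappa)$ is the last
subgroup of a single $\kappa$-chain. This has the following consequences.
\begin{itemize}
\item $S(\aleph_0)=0$ by (a), and $|S(\kappa^+)|\le2^{2^\kappa}$ by (b).
\item If $nH_l\not\subset S(\kappa)$, then $|nY/S(\kappa)|\ge\kappa$ for all $Y\in\U_l$. Otherwise the
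chain could be extended by the pair $(l,|n|)$.
\item If $\kappa$ is an uncountable limit cardinal, then $S(\kappa)=S(\mu)$ for some infinite
$\mu<\kappa$.
\item If $\kappa>|G|$, then $S(\kappa)$ equals $H=H_1+\dots+H_s$.
\end{itemize}

If $H=0$, then $X$ is finite and any precompact Hausdorff group topology will do. So let $H\ne0$. The
subgroup $S(\kappa)$ is determined by the ideals $\{n:nH_l\subset S(\kappa)\}$ of $\IZ$, which increase
with $\kappa$. It therefore takes finitely many values, and each non-zero value first appears at a
successor cardinal. Thus there are infinite cardinals $\kappa_1<\dots<\kappa_t$ with
$$
S(\kappa_1)=0,\qquad S(\kappa_j^+)=S(\kappa_{j+1})\ \text{ for }j<t,\qquad S(\kappa_t^+)=H.
$$

Apply Theorem~\ref{t:hom} to the quotient maps $\rho_j:G\to A_j=G/S(\kappa_j)$ and the subgroups
$A'_j=S(\kappa_j^+)/S(\kappa_j)$. For $q_{lj}$ take the non-negative generator of
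$\{n:nH_l\subset S(\kappa_j)\}$. The resulting homomorphism $\Phi=(\varphi_j\circ\rho_j)_j$ is injective
on $H$, because every non-zero element of $H$ lies in some $S(\kappa_j^+)\setminus S(\kappa_j)$. Since
$\Phi(H_l)\subset\prod_jK_j[q_{lj}]$, the set $\Phi(X_l)$ is dense in $\Phi(H_l)$.

Let $\Psi$ be a homomorphism with kernel $H$ from $G$ to a power of $\IT$. Then $(\Phi,\Psi)$ embeds
$G$ in a compact group. In the induced topology $X_l$ is dense in $H_l$, so the closure of $X$ contains
every $C_l$. The reverse inclusion holds in every Hausdorff group topology.
\end{proof}

For Zariski dense sets this gives the solution of Problem~\ref{pr1} in abelian groups.

\begin{theorem}\label{main}
For a subset $X$ of an infinite abelian group $G$, the following are equivalent:
\begin{enumerate}
\item $X$ is potentially dense;
\item $X$ is dense in some precompact Hausdorff group topology on $G$;
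\item for every Zariski component $C$ of $G$, the set $X\cap C$ is not a finite union of thin sets.
\end{enumerate}
If $G$ is unbounded, then \textup{(3)} says that $X$ is not a finite union of thin sets.
\end{theorem}

\begin{proof}
Each of the three conditions implies that $X$ is Zariski dense. For (3) this holds because a proper
Zariski closed subset of $C$ is a finite union of sets $Y$ with $|nY|=1$ and $nG$ infinite for some
$n\ge1$, and such sets are thin. For a Zariski dense set, (3) is equivalent to ampleness by
Proposition~\ref{p:thin}. Now apply Theorem~\ref{main0}.
\end{proof}

We turn to Problem~\ref{pr2}. Our group is a central extension of a wreath product of the kind
introduced by Hall \cite{Hall}. The proof follows the scheme of Shelah \cite{Sh80}: first find a
countable neighbourhood, and then intersect it with a conjugate.

\begin{theorem}\label{solv}
For every odd prime $p$ there is a non-topologizable group $\Gamma$ with a central subgroup $Z$ of order
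$p$ such that $\Gamma/Z$ is the restricted wreath product $\IZ_p\wr\IZ^{(\w_1)}$. In particular, there
is a non-topologizable solvable group of cardinality $\aleph_1$ and derived length $3$.
\end{theorem}

\begin{proof}
Take $Q$, $V$ and $\lambda$ from Theorem~\ref{t:form}. The bilinear form $\lambda(u\bar v)$ is
skew-symmetric and $Q$-invariant. Let $E=V\times\IF_p$ with the multiplication
$$
(u,s)(v,t)=(u+v,\ s+t+\lambda(u\bar v)).
$$
The commutator of $(u,s)$ and $(v,t)$ is $(0,2\lambda(u\bar v))$. The group $Q$ acts on $E$ by the
automorphisms $(u,s)\mapsto(qu,s)$. Put $\Gamma=E\rtimes Q$ and $Z=\{0\}\times\IF_p$. Then $Z$ is central
and $\Gamma/Z=V\rtimes Q=\IZ_p\wr Q$.

Consider a Hausdorff group topology on $\Gamma$. Choose a neighbourhood $O$ of $1$ with $O\cap Z=\{1\}$.
Choose a neighbourhood $O_1\subset O$ of $1$ such that $[gyg^{-1},y']\in O$ for all $y,y'\in O_1$ and
$g\in\{1,x_0\}$. Let $U$ be the projection of $O_1\cap E$ to $V$. Commutators of elements of $E$ lie in
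$Z$, so $\lambda(gu\bar v)=0$ for all $u,v\in U$ and $g\in\{1,x_0\}$. By Theorem~\ref{t:form}, $U$ is
countable.

Choose a variable $x_\xi$ that occurs in no element of $U$. Then $U\cap x_\xi U=\{0\}$, and hence
$$
O_1\cap x_\xi O_1x_\xi^{-1}\cap E\subset O\cap Z=\{1\}.
$$
So the normal subgroup $E$ is discrete, and the centralizer in $\Gamma$ of any element of $E$ is open.
Let $e=(1_V,0)$. Conjugation by an element of $Eq$ sends $e$ to an element with first coordinate $q$.
Thus the centralizer of $e$ lies in $E$. It is both open and discrete, so $\Gamma$ is discrete.

The derived length of $\Gamma$ is at most $3$, and it equals $3$ by Proposition~\ref{p:solv}.
\end{proof}

\begin{remark}
By Proposition~\ref{p:solv}, no infinite non-topologizable solvable group has smaller cardinality or
smaller derived length. The introduction of \cite{KOO}, citing \cite{Hesse}, lists the groups with an
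infinite solvable normal subgroup among the topologizable groups and mentions no bound on their
cardinality. That statement holds for countable groups, and Theorem~\ref{solv} shows that it fails in
cardinality $\aleph_1$.
\end{remark}

The set $\Gamma\setminus\{1\}$ is Zariski dense by Proposition~\ref{p:solv}, but it is not potentially
dense, although $|\Gamma|\le2^{\mathfrak c}$. So the obstructions to potential density in solvable groups
go beyond those found in abelian groups. Our arguments leave the following questions open.

\begin{problem}
Describe the potentially dense subsets of metabelian groups.
\end{problem}

\begin{problem}
Is every countably infinite amenable group topologizable?
\end{problem}

\end{document}
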